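\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\beps}{\bm{\eps}}
\newcommand{\bom}{\bm{\omega}}
\newcommand{\frakr}{\mathfrak{r}}
\newcommand{\orho}{\overline{\rho}}
\newcommand{\urho}{\underline{\rho}}
\newcommand{\lel}{\lessapprox}
\newcommand{\Ot}{\widetilde O}
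\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assump}{Assumption}

\begin{document}

\title{Sharp limits of uncertainty quantification for compositional regression functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study inference on a regression function that is a composition of low-dimensional H\"older functions. One explicit exponent, different in general from the estimation exponent, is shown to govern the radius of honest confidence balls, the detection boundary, and the possibility of $\sqrt n$-inference on quadratic functionals and partially linear treatment effects. For compositions of $\beta$-smooth functions of $t$ variables, $\beta\geq1$, the effective dimension for inference is $t+t/\beta$. The upper bounds hold for every composition graph and every design. Matching lower bounds are proved for trees in which a sum can be formed ahead of the critical layer. As an application, balls around a deep Gaussian process posterior are calibrated so that they are honest and adapt as far as any method can.
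\end{abstract}

\paragraph{Keywords:} uncertainty quantification; nonparametric regression; composition of functions; deep Gaussian processes; minimax testing; double machine learning.

\textbf{MSC 2020:} Primary: 62G15, 62G08; Secondary: 62C20, 62G10.

\section{Introduction}

Consider $n$ independent copies $(\bX_i,Y_i)$ of a pair $(\bX,Y)$, where $\bX$ has an unknown distribution $\mu$ on $[-1,1]^d$ and
\begin{align}\label{eq.model}
Y=f(\bX)+\eps,\qquad \E[e^{s\eps}\,|\,\bX]\leq e^{s^2/2}\quad\text{for all } s\in\R.
\end{align}
The noise is thus centered and sub-Gaussian, and its law may depend on $\bX$. This covers binary responses as well as the \emph{Gaussian model}, in which $\eps$ is standard normal and independent of $\bX$. We assume that $f$ is a composition of H\"older functions with few arguments each. Estimation under this assumption is well understood. Deep networks \cite{SH,KL} and deep Gaussian process (DGP) posteriors \cite{FSH,CR} converge at a rate that does not involve $d$, while Gaussian process priors can be slower by a power of $n$ \cite{GRS}.

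Finocchio and Schmidt-Hieber \cite{FSH} name uncertainty quantification as the advantage of a DGP over a network. A contraction rate, however, does not tell us whether error bars are valid, or how small valid error bars can be. For a $\beta$-smooth function of $t$ variables, such questions are governed by a second rate, $n^{-2\beta/(4\beta+t)}$, which is faster than the estimation rate. It is the detection boundary \cite{IS} and the smallest radius of an honest confidence ball, so that honest balls adapt up to smoothness $2\beta$ \cite{RV,CL,Baraud}; see \cite{SVZ} for Bayesian procedures and \cite{AL} for rough designs. Its square is the second-order error in the estimation of quadratic functionals and treatment effects, which leads to the condition $4\beta>t$ for $\sqrt n$-inference \cite{BR,RLTV,RTLV,NR}.

To our knowledge, this second rate has not been determined for compositions. The closest results concern additive models \cite{GI}, testing against two-layer composite functions in the supremum norm \cite{LP}, and credible balls for networks over a Sobolev ball of known smoothness \cite{FS}. Inference with deep networks is usually justified through the estimation rate alone, which is required to be faster than $n^{-1/4}$ \cite{DML,FLM}. That requirement cannot be relaxed if nothing but the rate is known \cite{BKW}. One might therefore expect a composition to behave either like its hardest component, as it does for estimation, or like a class without exploitable structure.

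The main contribution of this work is to find the second rate, and it turns out that in general neither expectation is right. The table shows the outcome for a tree of depth at least three whose nodes are $\beta$-smooth functions of $t\geq2$ variables, with $\beta\geq1$. The estimation rate is $n^{-\beta/(2\beta+t)}$ in all three columns. The last two rows refer to the case where the condition in the first row holds.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
 & one component & composition & estimation rate only\\ \hline
$\sqrt n$-inference & $4\beta>t$ & $4\beta>t+t/\beta$ & $4\beta>2t$\\
smallest honest radius & $n^{-2\beta/(4\beta+t)}$ & $n^{-2\beta/(4\beta+t+t/\beta)}$ & $n^{-2\beta/(4\beta+2t)}$\\
adaptation up to & $2\beta$ & $2\beta^2/(\beta+1)$ & $\beta$
\end{tabular}
\end{center}
The general formula allows any depth and any positive smoothness indices and in-degrees.

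The upper bounds rest on a decomposition of a composition into logarithmically many terms. Each term lies in a linear space that is unknown but belongs to a known finite family, and large spaces come from small families. The decomposition is inspired by Bony's paralinearization \cite{Bony}. We combine it with model selection for quadratic forms, an idea of Laurent and Massart \cite{LM}, and with a weighting of residuals that goes back to Rao \cite{Rao}, see also \cite{CJN}. The lower bounds use Ingster's second moment method \cite{IS}, with a prior under which an inner layer scrambles the phase of an outer layer.

Section~\ref{sec.model} defines the classes and the new exponent. Section~\ref{sec.constr} constructs the statistic behind all upper bounds, and Section~\ref{sec.main} contains the main results. Lower bounds follow in Section~\ref{sec.lower} and examples in Section~\ref{sec.examples}. Section~\ref{sec.disc} draws the consequences for DGP posteriors. The proofs are collected in the appendix.

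\textit{Notation:} Bold letters are vectors, with norms $|\cdot|_2$ and $|\cdot|_\infty$. We write $\|\cdot\|_\infty$ for the supremum norm, and $\|\cdot\|_\mu$ and $\langle\cdot,\cdot\rangle_\mu$ for the norm and inner product of $L^2(\mu)$. For matrices, $\|\cdot\|_F$ and $\|\cdot\|_{op}$ are the Frobenius and operator norms, and $\preceq$ is the positive semidefinite order. The symbol $\lesssim$ hides a constant factor. The constant $C$ may change from line to line and depends only on the function class.

\section{Composition structure and the inference exponent}\label{sec.model}

We use the classes of \cite{SH,FSH}. Let $\mC_t^\beta(K)$ be the set of functions from $[-1,1]^t$ to $[-1,1]$ with $\beta$-H\"older norm at most $K$. This norm controls the derivatives up to order $\lceil\beta\rceil-1$ and the H\"older seminorms, with exponent $\beta-\lceil\beta\rceil+1$, of the highest of them. Its normalization is immaterial, since the results hold for every $K>0$.

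A \emph{composition structure} $\eta$ consists of a directed graph and smoothness indices $\beta_0,\dots,\beta_q>0$. The graph has $d$ input nodes, followed by layers $0,\dots,q$, and layer $q$ is a single output node. Every node in layer $i$ has $t_i$ parents, which lie in layer $i-1$, or among the inputs if $i=0$. If each node in layer $i$ applies a function from $\mC_{t_i}^{\beta_i}(K)$ to the values of its parents, the output is a function $f=h_q\circ\dots\circ h_0$ on $[-1,1]^d$. The set of all these functions is $\mF(\eta,K)$.

Set $p_{-1}:=0$ and
\begin{align}\label{eq.p}
p_i:=\frac{t_i}{\beta_i}\vee\frac{p_{i-1}}{\beta_i\wedge1},\qquad p=p(\eta):=p_q.
\end{align}
The estimation rate in \cite{SH,FSH} is $\frakr_n(\eta)=n^{-1/(2+p)}$. We define the \emph{inference exponent} and the associated rate by
\begin{align}\label{eq.tau}
\tau=\tau(\eta):=\max_{i=0,\dots,q}\frac{p_{i-1}+(t_i\vee p_{i-1})}{\beta_i},\qquad \rho_n(\eta):=n^{-2/(4+\tau)}.
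\end{align}
Induction over the layers gives $p\leq\tau\leq2p$. For a single H\"older ball $\tau=p$, whereas $\tau=2p$ means that $\rho_n=\frakr_n$.

To see where \eqref{eq.tau} comes from, consider $g\circ h$ with $g\in\mC^\beta_t(K)$. A signal of size $\rho$ can be placed at frequency $M=\rho^{-1/\beta}$ of $g$. It then lies in a space of dimension $D=M^t$. To know this space, one must know $h$ up to an error $1/M$, which leaves $e^H$ possibilities with $H=M^{p_{i-1}}$. A search over $e^H$ chi-square statistics with $D$ degrees of freedom detects the signal once $n\rho^2$ exceeds $\sqrt{(D+H)H}$, and this gives the $i$-th term in \eqref{eq.tau}. The difficulty is to show that interactions between different frequencies and layers never cost more. The next definition makes this precise.

Given a resolution $\rho\in(0,1]$, write $u\lel v$ or $u=\Ot(v)$ if $|u|\leq C\log^C(e/\rho)\,v$.

\begin{definition}\label{def.type}
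Let $0<p\leq\tau$. A class $\mG$ of functions on $[-1,1]^d$ has \emph{type} $(p,\tau)$ if the following holds for every $\rho\in(0,1]$. There are $J\lel1$ triples $(A_a,D_a,H_a)\in[\rho,1]\times[1,\infty)^2$ with
\begin{align}\label{eq.type}
D_a+H_a\lel A_a^{-p},\qquad (D_a+H_a)H_a\lel\rho^{-\tau},
\end{align}
and families $\mL_a$ of at most $e^{H_a}$ linear spaces of continuous functions, each of dimension at most $D_a$, such that every $f\in\mG$ admits functions $f_a\in V_a\in\mL_a$ with
\begin{align*}
\|f_a\|_\infty\lel A_a,\qquad \Big\|f-\sum_{a=1}^Jf_a\Big\|_\infty\lel\rho.
\end{align*}
\end{definition}

Multiplying a class by a constant preserves its type. By concatenating the families, the union and the sum of classes of types $(p,\tau)$ and $(p',\tau')$ have type $(p\vee p',\tau\vee\tau')$.

\begin{theorem}[Decomposition]\label{thm.type}
For every composition structure $\eta$ and every $K>0$, the class $\mF(\eta,K)$ has type $(p(\eta),\tau(\eta))$.
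\end{theorem}

\section{Estimating the energy of the noise}\label{sec.constr}

All our procedures are derived from an estimator of the realized noise energy
\begin{align*}
S_n:=\frac1n\sum_{i=1}^n\eps_i^2.
\end{align*}
We construct it for an arbitrary class $\mG$ of type $(p,\tau)$.

\textbf{Step 0. Resolution.} Take the families $\mL_1,\dots,\mL_J$ of Definition~\ref{def.type} at resolution
\begin{align*}
\orho_n:=n^{-2/(4+\tau)}\vee n^{-1/p},
\end{align*}
numbered so that $H_1\leq\dots\leq H_J$. Identify each function with the vector of its values at the design points. Every $V\in\mL_a$ then becomes a subspace of $\R^n$.

\textbf{Step 1. Covariance matrices.} By John's theorem \cite{John}, the ellipsoid $\mathcal E$ of maximal volume in $V\cap[-1,1]^n$ satisfies $V\cap[-1,1]^n\subseteq\sqrt{\dim V}\,\mathcal E$. Write $\mathcal E=\{\Gamma_V^{1/2}\bu:|\bu|_2\leq1\}$ with $\Gamma_V\succeq0$. For $V\in\mL_a$, the matrix $\Gamma_V$ has rank at most $D_a$, its diagonal entries are at most one, and
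\begin{align}\label{eq.john}
\text{every }\bv\in V\text{ equals }\Gamma_V^{1/2}\bu\text{ for some }\bu\text{ with }|\bu|_2^2\leq D_a|\bv|_\infty^2.
\end{align}
For a selection $s=(V_1,\dots,V_J)\in\mL_1\times\dots\times\mL_J$, set $\Gamma_s:=(12J)^{-1}\sum_a\Gamma_{V_a}$.

\textbf{Step 2. Weighted residuals.} Let $\Gamma\succeq0$ have diagonal entries at most $1/12$. Put $R:=(I+\Gamma)^{-1}$, solve the equations $\sum_jR_{ij}^2w_j=1$, $i=1,\dots,n$, and define
\begin{align*}
Q(\Gamma):=R\diag(\bw)R.
\end{align*}

\begin{lemma}\label{lem.Q}
The solution $\bw$ exists and is unique. The matrix $Q(\Gamma)$ has unit diagonal and satisfies $0\preceq Q(\Gamma)\preceq\frac32R\preceq\frac32I$. For any two matrices $\Gamma,\Gamma'$ as above,
\begin{align*}
\|Q(\Gamma)-Q(\Gamma')\|_F\leq8\sqrt{\operatorname{rank}(\Gamma-\Gamma')}.
\end{align*}
\end{lemma}

\textbf{Step 3. Minimization.} With $\bY=(Y_1,\dots,Y_n)^\top$, define
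\begin{align*}
\widehat S_n:=\frac1n\min_s\bY^\top Q(\Gamma_s)\bY.
\end{align*}

\noindent\textbf{Some remarks on the construction.} The vector $R\bY$ contains the residuals of a Gaussian process regression with prior covariance $\Gamma$. For compositions, $\widehat S_n$ therefore searches over Gaussian processes whose kernels are built from coarse versions of the layers. The weights make the noise part of each quadratic form unbiased, whatever the noise variances are. The rank bound in Lemma~\ref{lem.Q} lets us pay for the families one at a time. This matters because the largest $D_a$ and the largest $H_a$ belong to different families, and their product can be much larger than $\rho^{-\tau}$.

\section{Main results}\label{sec.main}

Throughout this section the design distribution is unknown and arbitrary. In particular, it need not have a density.

\begin{theorem}[Noise energy]\label{thm.energy}
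Let $\mG$ have type $(p,\tau)$, let $n\geq3$, and set $e_n:=C(\log n)^C\orho_n^2$ with $C=C(\mG)$ sufficiently large. In model \eqref{eq.model}, with probability at least $1-1/n$, we have $\widehat S_n\geq S_n-e_n$ whatever the regression function is, and also $\widehat S_n\leq S_n+e_n$ if $f\in\mG$.
\end{theorem}

For $\mG=\mF(\eta,K)$ we write
\begin{align*}
\orho_n(\eta)=\rho_n(\eta)\vee n^{-1/p},\qquad \urho_n(\eta):=\rho_n(\eta)\wedge n^{-1/4}.
\end{align*}
Because $p\leq\tau$, both rates equal $\rho_n(\eta)$ if $\tau\leq4$. The first application attaches an honest radius to any estimator, by sample splitting as in \cite{RV}.

\begin{theorem}[Confidence balls]\label{thm.ball}
Fix $\eta$ and $K$. Let $\widehat f$ be an estimator with values in $[-1,1]$ that uses the first $\lfloor n/2\rfloor$ observations, $n\geq6$. There is a statistic $\widehat r$ such that, for every $f\in\mF(\eta,K)$ in model \eqref{eq.model}, with probability at least $1-3/n$,
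\begin{align*}
\|\widehat f-f\|_\mu\ \leq\ \widehat r\ \leq\ 2\|\widehat f-f\|_\mu+C(\log n)^C\orho_n(\eta).
\end{align*}
In the Gaussian model, there is such a statistic with $\urho_n(\eta)$ in place of $\orho_n(\eta)$.
\end{theorem}

The cap $n^{-1/4}$ for known noise variance is classical \cite{Li}. With $\widehat f=0$, the theorem gives a consistent test of $f=0$ against all $f\in\mF(\eta,K)$ whose norm exceeds the last term in the display.

For the second application, suppose that we also observe a variable $Z=g(\bX)+\zeta$, where $\zeta$ satisfies the same condition as $\eps$. The two errors may be dependent. Let $\mP(\eta,\eta',K)$ be the set of all such laws of $(\bX,Y,Z)$ with $f\in\mF(\eta,K)$ and $g\in\mF(\eta',K)$. Consider
\begin{align*}
\psi:=\E[\Cov(Y,Z|\bX)]=\E[\eps\zeta],\qquad \theta:=\frac{\E[\Cov(Y,Z|\bX)]}{\E[\Var(Z|\bX)]}.
\end{align*}
For $Z=Y$, the first functional is the mean noise variance $\E[Y^2]-\int f^2\,d\mu$. The second is the coefficient of $Z$ in a partially linear model. For a treatment indicator $Z$ without unmeasured confounding, it is the variance-weighted average treatment effect \cite{RLTV}.

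\begin{theorem}[Functionals]\label{thm.func}
There is one estimator $\widehat\psi$, which uses no knowledge of $\eta,\eta',K$ or $\mu$, such that for all $\eta,\eta',K$ and all $\delta>0$,
\begin{align*}
\sup_{\P\in\mP(\eta,\eta',K)}\P\bigg(\Big|\widehat\psi-\frac1n\sum_{i=1}^n\eps_i\zeta_i\Big|>n^\delta\big(\orho_n(\eta)\vee\orho_n(\eta')\big)^2\bigg)\xrightarrow{n\to\infty}0.
\end{align*}
There is also one estimator $\widehat\theta$ such that, whenever $\tau(\eta)\vee\tau(\eta')<4$ and $\E[\zeta^2]>0$,
\begin{align*}
\sqrt n(\widehat\theta-\theta)\xrightarrow{d}\mathcal N\Big(0,\frac{\E[\zeta^2(\eps-\theta\zeta)^2]}{\E[\zeta^2]^2}\Big).
\end{align*}
\end{theorem}

In particular, uniformly over $\mP(\eta,\eta,K)$, we have $\widehat\psi-\psi=O_\P(n^{-\kappa(\eta)+\delta})$ for every $\delta>0$, with
\begin{align}\label{eq.kappa}
\kappa(\eta):=\frac12\wedge\frac4{4+\tau}\wedge\frac2p.
\end{align}
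If $\tau<4$, both estimators are asymptotically equivalent to the sample versions computed from the true errors. The usual rate condition $\frakr_n\ll n^{-1/4}$ of double machine learning reads $2p<4$, which is more restrictive whenever $\tau<2p$.

\section{On the optimality of the rates}\label{sec.lower}

Lower bounds require a condition on the graph. For instance, if all $t_i=1$ and all $\beta_i=\beta>1$, the class is contained in a univariate H\"older ball and composition adds no difficulty. The following condition ensures that the layer before the critical one can add two quantities that depend on different inputs.

\begin{assump}\label{ass.tree}
\begin{enumerate}
\item[(i)] The graph is a tree: every node except the output has exactly one child.
\item[(ii)] The maximum in \eqref{eq.tau} is attained at $i=0$, or at some $i\geq2$ with $t_{i-1}\geq2$ and $p_{i-1}=p_{i-2}/(\beta_{i-1}\wedge1)$.
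\end{enumerate}
\end{assump}

Once sums are allowed, part (ii) excludes no sequence $(t_i,\beta_i)_i$. If the maximum is attained at $i\geq1$, insert before layer $i$ a layer with in-degree two and sufficiently large smoothness. This changes neither $p$ nor $\tau$, and (ii) then holds.

\begin{theorem}[Lower bounds]\label{thm.lower}
Let $\eta$ satisfy Assumption~\ref{ass.tree} and let $K>0$.
\begin{enumerate}
\item[(i)] Consider the Gaussian model with uniform design, and let $\P_f$ be the law of the sample. Put $\ell_n:=\urho_n(\eta)(\log n)^{-p-3}$. For large $n$, there are probability measures $\nu_n$ on $\{f\in\mF(\eta,K):\|f\|_\mu\geq\ell_n\}$ such that the total variation distance between $\P_0$ and $\int\P_f\,d\nu_n(f)$ tends to zero. Consequently, if $\widehat C_n$ has asymptotic coverage at least $1-\gamma$ uniformly over $\mF(\eta,K)$, then its $L^2(\mu)$-diameter satisfies
\begin{align*}
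\liminf_n\P_0\big(\operatorname{diam}\widehat C_n\geq\ell_n\big)\geq1-2\gamma.
\end{align*}
\item[(ii)] For every $\delta>0$,
\begin{align*}
\liminf_n\ \inf_{\widehat\psi}\ \sup_{\P\in\mP(\eta,\eta,K)}\P\big(|\widehat\psi-\psi|\geq n^{-\kappa(\eta)-\delta}\big)\geq\frac12.
\end{align*}
\item[(iii)] If $\tau>4$, neither $\psi$ nor $\theta$ has a uniformly $\sqrt n$-consistent estimator over $\mP(\eta,\eta,K)$. This remains true if the design is known to be uniform, $Y,Z\in\{-1,1\}$, and $\Var(Z|\bX)\geq1/2$.
\end{enumerate}
\end{theorem}

Under Assumption~\ref{ass.tree}, the detection boundary and the smallest honest radius in the Gaussian model are therefore $\urho_n(\eta)$, up to logarithmic factors, and \eqref{eq.kappa} is the minimax exponent for $\psi$. The term $2/p$ is not specific to compositions. It is the price of an arbitrary design, and for $q=0$ it gives the rate $n^{-2\beta/t}$ that is familiar from fixed designs \cite{CLW}.

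The proof uses at most $2\max_it_i$ inputs and equally many nodes per layer. Hence the tree condition can be dropped if the graph is unknown, that is, for the union over all graphs with given in-degrees and widths, provided $d$ and the widths of layers $0,\dots,q-1$ are at least $2\max_it_i$. The upper bounds cover this finite union as well.

\section{Examples of composition structures}\label{sec.examples}

\subsection{Homogeneous trees}
Let the graph be a tree with $q\geq2$, and let $t_i=t\geq2$ and $\beta_i=\beta$ for all $i$. Assumption~\ref{ass.tree} holds with $i=q$. For $\beta\geq1$, we find $p=t/\beta$ and $\tau=(t+t/\beta)/\beta$, which gives the table in the introduction.

Take $\beta=2$. If $t=5$, the estimation rate $n^{-2/9}$ is slower than $n^{-1/4}$, but $\tau=15/4$ and $\sqrt n$-inference is possible. If $t=6$, then $\tau=9/2$ and $\sqrt n$-inference is impossible, although it is possible for a single twice differentiable function of six variables.

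For $\beta\leq1$, we find $p=t/\beta^{q+1}$ and $\tau=2p$. The minimax rate for $\psi$ is then the square of the estimation rate, up to a factor $n^{o(1)}$. The structure-agnostic bound of \cite{BKW} cannot be improved here, even if the graph is known.

\subsection{Generalized additive models}
Functions $f(\bx)=h(\sum_{j=1}^dg_j(x_j))$ with $d\geq2$ correspond to $(t_0,t_1,t_2)=(1,d,1)$ and a large $\beta_1$. Assumption~\ref{ass.tree} holds. The functions used in the lower bounds have a linear middle layer, so they are themselves generalized additive.

Let $h$ and the $g_j$ be $\beta$-smooth with $\beta\geq1$. The unknown link does not affect the estimation rate $n^{-\beta/(2\beta+1)}$ \cite{HM,SH}. It does affect inference, since
\begin{align*}
\rho_n=n^{-2\beta/(4\beta+1)}\ \text{ for the additive model},\qquad \rho_n=n^{-2\beta/(4\beta+1+1/\beta)}\ \text{ with an unknown link}.
\end{align*}
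For Lipschitz components the second rate is $n^{-1/3}$, the estimation rate. An honest ball then cannot shrink polynomially faster at $f=0$ than it does in the worst case. For $\beta<1$ we have $\tau=2/\beta^2$, and the unknown link moves the threshold for $\sqrt n$-inference from $\beta=1/4$ to $\beta=1/\sqrt2$.

\section{DGP posteriors and honest error bars}\label{sec.disc}

We return to the Gaussian model. Consider a DGP prior of \cite{FSH} with smoothness range $[\beta_-,\beta_+]$ and H\"older radius $K$, built from truncated wavelet series or rescaled stationary processes. Theorem~2 and Section~6 of \cite{FSH} show the following. If the smoothness indices of $\eta'$ lie in $(\beta_-,\beta_+)$, then the expected posterior mass outside the $L^2(\mu)$-ball of radius $(\log n)^C\frakr_n(\eta')$ around the truth tends to zero, uniformly over $\mF(\eta',K)$.

\begin{corollary}\label{cor.dgp}
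\begin{enumerate}
\item[(i)] Let $\widehat f$ be the pointwise posterior median given the first half of the sample. The ball of Theorem~\ref{thm.ball} has coverage at least $1-3/n$ over $\mF(\eta,K)$. For every $\eta'$ as above, uniformly over $\mF(\eta,K)\cap\mF(\eta',K)$, its radius is at most $(\log n)^C(\frakr_n(\eta')\vee\urho_n(\eta))$ with probability tending to one.
\item[(ii)] Let $\mu$ be uniform, let $\eta$ satisfy Assumption~\ref{ass.tree}, and suppose that $\tau\wedge4>2/\beta_+$. Take the smallest ball around the posterior median with posterior mass at least $1-\gamma\in(0,1)$, and multiply its radius by any deterministic factor $n^{o(1)}$. The worst-case coverage of this set over $\mF(\eta,K)$ tends to zero.
\end{enumerate}
\end{corollary}

Neither term of the radius in (i) can be avoided in general. The first is the estimation rate. The second is forced by Theorem~\ref{thm.lower}, because every class contains the zero function. For generalized additive models with Lipschitz components, part (ii) applies as soon as $\beta_+>1$.

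\subsection{Computational challenges and open cases}
The minimum in Step~3 runs over exponentially many selections, so the results describe statistical limits and do not provide a practical algorithm. We have not determined the logarithmic factors, the boundary case $\tau=4$, or the exact exponent for graphs that violate Assumption~\ref{ass.tree}. If $f$ and $g$ have different structures, Theorem~\ref{thm.func} uses the worse of the two and is not claimed to be sharp.

\appendix
\section{Proofs}

\subsection{Proofs for Section~\ref{sec.model}}

\begin{proof}[Proof of Theorem~\ref{thm.type}]
A function $g\in\mC_t^\beta(K)$ extends to a $4$-periodic function on $\R^t$ with H\"older norm $\lesssim1$. Let $\mT_M$ be the space of $4$-periodic trigonometric polynomials of degree at most $M$ in each variable, so that $\dim\mT_M\lesssim M^t$. By the inequalities of Jackson and Bernstein,
\begin{align}\label{eq.LP}
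g=\sum_{M=1,2,4,\dots}g_M,\qquad g_M\in\mT_M,\qquad \|\partial^{\bm\alpha}g_M\|_{L^\infty(\R^t)}\lesssim M^{|\bm\alpha|-\beta}\quad\text{for }|\bm\alpha|\leq2.
\end{align}
The terms with $M>\rho^{-1/\beta}$ add up to $O(\rho)$, and there are $\Ot(1)$ other terms. Using the triples $(M^{-\beta},\dim\mT_M,1)$, we see that the functions computed in layer $0$ form a class of type $(t_0/\beta_0,t_0/\beta_0)$.

By induction over the layers, it remains to prove the following. Let $\mG$ be a class of type $(p,\tau)$ whose members take values in $[-1,1]$. Then the functions $g(h)$, with $g\in\mC_t^\beta(K)$ and $h=(h_1,\dots,h_t)\in\mG^t$, form a class of type
\begin{align*}
(p',\tau')=\Big(\frac t\beta\vee\frac p{\beta\wedge1},\ \ \tau\vee\frac{p+(t\vee p)}\beta\Big).
\end{align*}
Fix $\rho$. By \eqref{eq.LP}, it suffices to decompose $g_M(h)$ for each $M\leq\rho^{-1/\beta}$, with constants that do not depend on $M$.

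\emph{Coarse versions of $h$.} Apply Definition~\ref{def.type} to $\mG$ at resolution $\sigma:=\rho^{1/(\beta\wedge1)}$, and write $h_j=\sum_ah_{ja}+\Ot(\sigma)$. In each $V\in\mL_a$, the supremum norm ball of radius $\Ot(A_a)$ has a $\sigma$-net of log-cardinality $\Ot(D_a)$. Let $\widetilde h_{ja}$ be a net point within $\sigma$ of $h_{ja}$. For $\sigma\leq B\leq1$, define $h^B$ by $h_j^B:=\sum_{a:A_a>B}\widetilde h_{ja}$. By the first bound in \eqref{eq.type}, $h^B$ ranges over a fixed set of log-cardinality $\Ot(B^{-p})$ as $h$ varies. Moreover,
\begin{align}\label{eq.coarse}
h_j-h_j^B=\sum_{a:A_a\leq B}h_{ja}+\Ot(\sigma)=\Ot(B).
\end{align}

\emph{Choice of a cutoff.} Let $B_-:=\rho M^{\beta-1}$, which lies in $[\sigma,1/M]$. If $\beta\leq1$, put $B_*:=B_-$. If $\beta>1$, let $B_+:=(\rho M^{\beta-2})^{1/2}$, which lies in $[B_-,1/M]$, and let $B_*$ be the point of $[B_-,B_+]$ closest to $M^{-t/p}$. For $\beta>1$ we have
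\begin{align}\label{eq.ends}
M^tB_-^{-p}\leq\rho^{-\tau'},\qquad B_+^{-2p}\leq\rho^{-\tau'}.
\end{align}
Indeed, both left-hand sides are monotone in $M$. At $M=1$ they equal $\rho^{-p}$, and $p\leq\tau$. At $M=\rho^{-1/\beta}$ they equal $\rho^{-(t+p)/\beta}$ and $\rho^{-2p/\beta}$. Next, for every $\beta$,
\begin{align}\label{eq.budget}
(M^t+B_*^{-p})B_*^{-p}\leq2\rho^{-\tau'}.
\end{align}
For $\beta\leq1$ this follows from $M^t\leq\rho^{-t/\beta}$ and $B_*^{-p}\leq\rho^{-p/\beta}$. For $\beta>1$ it follows from \eqref{eq.ends}, because $B_*\geq B_-$ and $B_*^{-p}\leq M^t\vee B_+^{-p}$.

\emph{Terms that are linear in $g_M$.} Choose $1/M=B_0\geq\dots\geq B_m=B_*$ with $B_{l-1}\leq2B_l$ and $m\lel1$. Then
\begin{align*}
g_M(h^{B_*})=g_M(h^{B_0})+\sum_{l=1}^m\big(g_M(h^{B_l})-g_M(h^{B_{l-1}})\big).
\end{align*}
Once the coarse versions of $h$ in the $l$-th term are fixed, that term is a linear image of $g_M\in\mT_M$. It therefore comes from a family with $D\lesssim M^t$ and $H\lel B_l^{-p}$. By \eqref{eq.LP} and \eqref{eq.coarse}, its supremum norm is $\Ot(A)$ with $A:=M^{1-\beta}B_l$. This includes $l=0$. Since $B_-\leq B_l\leq1/M$, we have $\rho\leq A\leq M^{-\beta}\wedge B_l^{\beta\wedge1}$. Hence $D+H\lel A^{-p'}$, and \eqref{eq.budget} gives $(D+H)H\lel\rho^{-\tau'}$.

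If $B_*=B_-$, then $g_M(h)-g_M(h^{B_*})=\Ot(M^{1-\beta}B_-)=\Ot(\rho)$, and the decomposition is complete.

\emph{Terms that are linear in $h_{ja}$.} In the remaining case, $\beta>1$, $\sigma=\rho$ and $B_*\leq B_+\wedge M^{-t/p}$. Expand $g_M$ to first order around $h$. The remainder is $\Ot(M^{2-\beta}B_+^2)=\Ot(\rho)$. In \eqref{eq.coarse}, the error term and the terms with $A_a<B_-$ contribute $\Ot(M^{1-\beta}B_-)=\Ot(\rho)$. Thus
\begin{align*}
g_M(h)-g_M(h^{B_*})=\sum_{j=1}^t\ \sum_{a:B_-\leq A_a\leq B_*}\partial_jg_M(h)\,h_{ja}+\Ot(\rho).
\end{align*}
Fix $j$ and $a$ in this sum, and put $B:=1\wedge(B_+^2/A_a)$, so that $B\geq B_+\geq A_a$. The functions $\partial_jg_M$ lie in a bounded subset of $\mT_M$, which has a $\rho$-net of log-cardinality $\Ot(M^t)$. Let $u$ be a net point within $\rho$ of $\partial_jg_M$. Replacing $\partial_jg_M(h)$ by $u(h^B)$ changes the term by $\Ot((M^{2-\beta}B+\rho)A_a)=\Ot(\rho)$. The multiplier $u(h^B)$ is bounded by a constant and ranges over a fixed set of log-cardinality
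\begin{align*}
H'\lel M^t+B^{-p}\lesssim M^t+(A_a/B_+^2)^p.
\end{align*}
The function $u(h^B)h_{ja}$ lies in a space $u(h^B)V$ with $V\in\mL_a$. These spaces form a family with triple $(A_a,D_a,H_a+H')$. From $A_a\leq M^{-t/p}$ and $A_a\leq B$ we get $H'\lel A_a^{-p}$, so the first bound in \eqref{eq.type} holds. For the second, \eqref{eq.ends} gives
\begin{align*}
(D_a+H_a+H')(H_a+H')\lel\rho^{-\tau}+A_a^{-p}H'\lel\rho^{-\tau}+M^tB_-^{-p}+B_+^{-2p}\leq3\rho^{-\tau'}.
\end{align*}
We have used $\Ot(1)$ families, and none of them depends on $g$ or $h$.
\end{proof}

\subsection{Proofs for Section~\ref{sec.constr}}

\begin{proof}[Proof of Lemma~\ref{lem.Q}]
We have $0\preceq R\preceq I$ and $R\succeq I-\Gamma$, so $R_{ii}\geq11/12$. The symmetric matrix $G:=(R_{ij}^2)_{i,j}$ has nonnegative entries, row sums $(R^2)_{ii}\leq1$, and diagonal entries at least $5/6$. The absolute row sums of $I-G$ are therefore at most $1/3$, and so is $\|I-G\|_{op}$. By the Neumann series, $G$ is invertible, $\|G^{-1}\|_{op}\leq3/2$, and $\bw=G^{-1}\mathbf 1$ has entries in $[1/2,3/2]$. The diagonal of $Q(\Gamma)$ is $G\bw=\mathbf 1$, and $0\preceq Q(\Gamma)\preceq\frac32R^2\preceq\frac32R$.

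Let primes refer to $\Gamma'$, and let $D$ be the rank of $\Gamma-\Gamma'$. The matrix $R-R'=R(\Gamma'-\Gamma)R'$ has rank $D$ and operator norm at most one, so $\|R-R'\|_F\leq\sqrt D$. Hence
\begin{align*}
N:=R\diag(\bw')R-R'\diag(\bw')R'
\end{align*}
satisfies $\|N\|_F\leq3\sqrt D$. The diagonal of $N$ is $G\bw'-\mathbf 1=G(\bw'-\bw)$, which gives $|\bw-\bw'|_2\leq\frac92\sqrt D$. The claim follows from $Q(\Gamma)-Q(\Gamma')=N+R\diag(\bw-\bw')R$.
\end{proof}

\subsection{Proofs for Section~\ref{sec.main}}

We use the Hanson--Wright inequality \cite[Theorem~1.1]{RuV} in the following form. If $\beps$ has independent coordinates with $\E e^{s\eps_i}\leq e^{s^2/2}$ for all $s$, and the matrix $N$ has zero diagonal, then for a universal constant $C$ and all $x>0$,
\begin{align}\label{eq.HW}
\P\big(|\beps^\top N\beps|>C\|N\|_F\sqrt x+C\|N\|_{op}\,x\big)\leq2e^{-x}.
\end{align}

\begin{proof}[Proof of Theorem~\ref{thm.energy}]
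Condition on the design and write $\bY=\bff+\beps$ and $\rho=\orho_n$. By the choice of $\rho$,
\begin{align}\label{eq.rho}
1\leq\rho^{-\tau/2}\leq n\rho^2,\qquad \rho^{-p}\leq n.
\end{align}
For a selection $s$, let $Q_{s,a}:=Q((12J)^{-1}\sum_{b\leq a}\Gamma_{V_b})$. Then $Q_{s,0}=I$ and $Q_s:=Q_{s,J}=Q(\Gamma_s)$. By Lemma~\ref{lem.Q}, the increment $Q_{s,a}-Q_{s,a-1}$ has zero diagonal, Frobenius norm at most $8\sqrt{D_a}$, and operator norm at most $3/2$. It depends only on $V_1,\dots,V_a$. Since the $H_a$ are ordered, it takes at most $e^{JH_a}$ values.

Put $x_a:=JH_a+\log(2(J+1)n)$. Apply \eqref{eq.HW} with $x=x_a$ to each value of the $a$-th increment, and the sub-Gaussian tail bound with $x=x_J$ to each variable $\bff^\top Q_s\beps$. With probability at least $1-1/n$, simultaneously for all $s$,
\begin{align*}
\big|\beps^\top Q_s\beps-|\beps|_2^2\big|&\lesssim\sum_{a=1}^J\big(\sqrt{D_ax_a}+x_a\big)\lel\rho^{-\tau/2}\leq n\rho^2,\\
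2|\bff^\top Q_s\beps|&\leq2|Q_s\bff|_2\sqrt{2x_J}\leq\bff^\top Q_s\bff+3x_J.
\end{align*}
The first line uses the second bound in \eqref{eq.type}, and the second line uses $Q_s^2\preceq\frac32Q_s$. On this event, for all $s$,
\begin{align}\label{eq.sandwich}
-\Ot(n\rho^2)\ \leq\ \bY^\top Q_s\bY-nS_n\ \leq\ 2\bff^\top Q_s\bff+\Ot(n\rho^2).
\end{align}
The left inequality proves the first assertion.

Now let $f\in\mG$, and let $s=(V_1,\dots,V_J)$ and $\bff_a\in V_a$ be as in Definition~\ref{def.type}. Put $R=(I+\Gamma_s)^{-1}$. Since $R\preceq(I+\Gamma_{V_a}/(12J))^{-1}$, property \eqref{eq.john} gives
\begin{align*}
\bff_a^\top R\bff_a\leq12JD_a|\bff_a|_\infty^2\lel A_a^{2-p}\leq1\vee\rho^{2-p}\leq n\rho^2,
\end{align*}
where the last step is \eqref{eq.rho}. Also $|\bff-\sum_a\bff_a|_2^2\lel n\rho^2$ and $R\preceq I$. The triangle inequality for the norm induced by $R$ yields $\bff^\top Q_s\bff\leq\frac32\bff^\top R\bff\lel n\rho^2$. The right inequality in \eqref{eq.sandwich} now proves the second assertion.
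\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ball}]
Condition on the first half of the sample. Let all sums run over the other $m\geq n/2$ observations. Theorems~\ref{thm.type} and~\ref{thm.energy} give $|\widehat S_m-S_m|\leq e_m$ with probability at least $1-2/n$. In the Gaussian model with $\tau>4$, we use $\widehat S_m:=1$ instead, and the same holds with $e_m:=C\sqrt{\log n/n}$.

Let $\Delta:=f-\widehat f$ and $\xi_i:=\Delta(\bX_i)^2+2\Delta(\bX_i)\eps_i$. Then $\E\xi_i=\|\Delta\|_\mu^2$, and $|\Delta|\leq2$ implies $\E|\xi_i|^k\leq k!\,C^k\|\Delta\|_\mu^2$ for $k\geq2$. By Bernstein's inequality, with probability at least $1-1/n$,
\begin{align*}
\Big|\frac1m\sum_i\xi_i-\|\Delta\|_\mu^2\Big|\leq\frac12\|\Delta\|_\mu^2+\frac{C\log n}n.
\end{align*}
The statistic $T:=m^{-1}\sum_i(Y_i-\widehat f(\bX_i))^2-\widehat S_m$ equals $m^{-1}\sum_i\xi_i+S_m-\widehat S_m$. Put $e:=e_m+C\log n/n$ and $\widehat r^{\,2}:=2(T+e)\vee0$. On the intersection of the two events, $\|\Delta\|_\mu^2\leq\widehat r^{\,2}\leq3\|\Delta\|_\mu^2+4e$.
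\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.func}]
Enumerate as $\mG_1,\mG_2,\dots$ the classes $\{(f\pm g)/2:f\in\mF(\eta,K),\,g\in\mF(\eta',K)\}$ with integer $K$ and rational smoothness indices. Each has type $(p(\eta)\vee p(\eta'),\tau(\eta)\vee\tau(\eta'))$. Let $\widehat S_n^{(k)}$ and $e_n^{(k)}$ be the quantities of Theorem~\ref{thm.energy} for $\mG_k$, and set
\begin{align*}
\widetilde S_n:=\min_{k\leq\sqrt n}\big(\widehat S_n^{(k)}+e_n^{(k)}\big).
\end{align*}
The lower bound in Theorem~\ref{thm.energy} holds for any regression function. Hence, with probability at least $1-n^{-1/2}$, we have $S_n\leq\widetilde S_n\leq S_n+2e_n^{(k)}$ for every $k\leq\sqrt n$ such that $\mG_k$ contains the regression function.

By the Cauchy--Schwarz inequality, the errors $(\eps\pm\zeta)/2$ satisfy the condition in \eqref{eq.model}. Define $\widehat\psi$ as $\widetilde S_n$ for the response $(Y+Z)/2$, minus $\widetilde S_n$ for the response $(Y-Z)/2$. The difference of the two noise energies is $n^{-1}\sum_i\eps_i\zeta_i$. Every $\mF(\eta,K)$ is contained in a class with integer radius and slightly smaller rational smoothness indices, and $p$ and $\tau$ are continuous in these indices. So there is a fixed $k$ such that $\mG_k$ contains all functions $(f\pm g)/2$ in question and $2e_n^{(k)}\leq n^\delta(\orho_n(\eta)\vee\orho_n(\eta'))^2$ for large $n$. This proves the first claim.

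Let $\widehat\theta$ be the ratio of $\widehat\psi$ for the pair $(Y,Z)$ to $\widehat\psi$ for the pair $(Z,Z)$. If both inference exponents are below four, the first claim shows that the numerator and the denominator equal $n^{-1}\sum_i\eps_i\zeta_i$ and $n^{-1}\sum_i\zeta_i^2$, up to $o_\P(n^{-1/2})$. The central limit theorem and Slutsky's lemma finish the proof.
\end{proof}

\subsection{Proofs for Section~\ref{sec.lower}}

\textbf{Building blocks.} Let $\phi_\ell(z):=|z|^{\beta_\ell}$ if $\beta_\ell<1$, and $\phi_\ell(z):=z$ otherwise. Fix $c>0$ so small that in every layer $\ell$ the functions
\begin{align*}
cz_1,\qquad c\phi_\ell(z_1),\qquad c\big(z_1+\phi_\ell(z_2)\big),\qquad c\big(\phi_\ell(z_1)+\phi_\ell(z_2)\big)
\end{align*}
belong to $\mC_{t_\ell}^{\beta_\ell}(K)$, the last two provided $t_\ell\geq2$. A path of nodes using the first function \emph{copies} a value, up to a constant factor. A path using the second \emph{amplifies} a nonnegative value: it raises the value to the power $\prod_\ell(\beta_\ell\wedge1)$, up to a constant factor. In a tree, different parents of a node have disjoint sets of ancestors, so they can be supplied from different inputs. Unused nodes compute zero.

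\begin{lemma}\label{lem.prior}
Let Assumption~\ref{ass.tree} hold and let $\mu$ be uniform. Let $\rho=n^{-\lambda}$ for a fixed $\lambda\geq2/(4+\tau)$, and put $a:=\rho(\log n)^{-p-2}$. For large $n$, there are probability measures $\nu_n$ on the set of $f\in\mF(\eta,K)$ with $\|f\|_\mu\geq a/2$ and $\|f\|_\infty\leq\rho/\log n$, such that
\begin{align}\label{eq.second}
\limsup_n\iint e^{2n\langle f,f'\rangle_\mu}\,d\nu_n(f)\,d\nu_n(f')\leq1.
\end{align}
\end{lemma}

\begin{proof}
We construct a random function that satisfies \eqref{eq.second} and has the other properties with probability tending to one. Conditioning on these properties increases the integral by a factor of at most $1+o(1)$. Primes denote independent copies.

Let $i$ be the index in Assumption~\ref{ass.tree}, and put $t:=t_i$ and $M:=\lceil\rho^{-1/\beta_i}\rceil$. The condition on $\lambda$ means that $n^2\rho^4\leq\rho^{-\tau}$. Suppose first that $i\geq2$. By the assumption and \eqref{eq.p}, there is $j\leq i-2$ with
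\begin{align*}
p_{i-1}=\frac{t_j}{\alpha\beta_j},\qquad \alpha:=\prod_{\ell=j+1}^{i-1}(\beta_\ell\wedge1).
\end{align*}

\emph{A random phase.} Let $N:=\lceil(M/\log^2n)^{1/(\alpha\beta_j)}\rceil$ and split $[-1,1]^{t_j}$ into $H:=N^{t_j}$ congruent cubes. Then
\begin{align}\label{eq.H}
H\geq M^{p_{i-1}}(\log n)^{-2p}.
\end{align}
Let $\varphi_1,\dots,\varphi_H$ be rescaled translates of a fixed smooth function, with $\varphi_b=1$ on the $b$-th cube and $\varphi_b=0$ outside the concentric cube of twice the side length. With independent standard normal $\xi_b$, define
\begin{align*}
\vartheta(\by):=\frac{\sqrt{\log n}}M\sum_{b=1}^H\xi_b\varphi_b(\by),\qquad \by\in\R^{t_j}.
\end{align*}
With probability tending to one, $\max_b|\xi_b|\lesssim\sqrt{\log n}$. For $B:=C\log n/M$ with $C$ large, we then have $|\vartheta|\leq B/2$, and the derivatives of $\vartheta/B$ of order $k$ are $O(N^k)$. The $\beta_j$-H\"older norm of $(B+\vartheta)^{1/\alpha}$ is therefore $O(B^{1/\alpha}N^{\beta_j})=o(1)$. A node in layer $j$ can thus compute any fixed multiple of $(B+\vartheta(\by))^{1/\alpha}$ from copies of $t_j$ inputs $\by$. Amplification in layers $j+1,\dots,i-1$ turns this into any prescribed positive multiple of $B+\vartheta(\by)$.

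Let $\chi$ be the average over $[-1,1]^{t_j}$ of $e^{\mathrm i\pi\omega\vartheta}$ or of $e^{\mathrm i\pi\omega(\vartheta\pm\vartheta')}$, where $\omega\geq M$. Since $\vartheta(\by)$ is centered normal with variance at least $\log n/M^2$, we have $|\E\chi|\leq n^{-\pi^2/2}\leq n^{-4}$. Changing one of the at most $2H$ normal variables changes $\chi$ by $O(1/H)$. The bounded differences inequality gives $\P(|\chi-\E\chi|>x)\leq4e^{-Hx^2/C}$. Hence $\chi\to0$ in probability and, uniformly in $\omega$,
\begin{align}\label{eq.chi}
\E\,e^{u_n|\chi|^2}\to1\qquad\text{whenever }0\leq u_n\leq n^2\text{ and }u_n=o(H).
\end{align}

Fix a node $v$ in layer $i$. Its value will be copied to the output.

\emph{Case $t\geq p_{i-1}$.} Here $\tau=(t+p_{i-1})/\beta_i$. Let the first parent of $v$ use the third building block, and let the other parents copy inputs. Then $v$ receives $c^i(x_1+B+\vartheta(\by),x_2,\dots,x_t)$, where $\bx$ and $\by$ are disjoint groups of inputs. With $D:=M^t$ and independent random signs $\sigma_{\bom}$, let
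\begin{align*}
P(\bz):=D^{-1/2}\sum_{\bom\in\{M+1,\dots,2M\}^t}\sigma_{\bom}\cos(\pi\bom^\top\bz),\qquad f:=aP\big(x_1+\vartheta(\by),x_2,\dots,x_t\big).
\end{align*}
Hoeffding's inequality on a grid of polynomial size shows that $\|P\|_\infty\lesssim\sqrt{\log n}$ with probability tending to one. In that case $\|f\|_\infty\leq\rho/\log n$. By Bernstein's inequality for trigonometric polynomials, $aP$ has $\beta_i$-H\"older norm $O(aM^{\beta_i}\sqrt{\log n})=o(1)$. This is unaffected by shifts and by fixed rescalings, so $f\in\mF(\eta,K)$.

Integrating over $\bx$ first gives $\|f\|_\mu^2=a^2/2$ and
\begin{align*}
\langle f,f'\rangle_\mu=\frac{a^2}{2D}\sum_{\bom}\sigma_{\bom}\sigma'_{\bom}\operatorname{Re}\chi_{\bom},
\end{align*}
where $\chi_{\bom}$ is the average of $e^{\mathrm i\pi\omega_1(\vartheta-\vartheta')}$. We average over the signs and then use convexity:
\begin{align*}
\E\,e^{2n\langle f,f'\rangle_\mu}\leq\E\exp\Big(\frac{n^2a^4}{2D^2}\sum_{\bom}|\chi_{\bom}|^2\Big)\leq\frac1D\sum_{\bom}\E\exp\Big(\frac{n^2a^4}{2D}|\chi_{\bom}|^2\Big).
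\end{align*}
By \eqref{eq.H}, $DH\geq\rho^{-\tau}(\log n)^{-2p}$. Thus $n^2a^4/D=o(H)$, and \eqref{eq.chi} gives \eqref{eq.second}.

\emph{Case $t<p_{i-1}$.} Here $\tau=2p_{i-1}/\beta_i$. Take two independent phases $\vartheta,\widetilde\vartheta$ on disjoint groups of inputs $\by,\widetilde\by$. With the fourth building block, the first parent of $v$ computes a fixed multiple of $2B+\vartheta(\by)+\widetilde\vartheta(\widetilde\by)$. Put
\begin{align*}
f:=a\cos\big(\pi M(\vartheta(\by)+\widetilde\vartheta(\widetilde\by))\big).
\end{align*}
Since $aM^{\beta_i}\to0$, we have $f\in\mF(\eta,K)$ with probability tending to one. The identity $2\cos^2z=1+\cos2z$ and $\chi\to0$ show that $\|f\|_\mu^2/a^2\to1/2$ in probability. Let $\chi_\pm$ and $\widetilde\chi_\pm$ be the averages of $e^{\mathrm i\pi M(\vartheta\pm\vartheta')}$ and $e^{\mathrm i\pi M(\widetilde\vartheta\pm\widetilde\vartheta')}$. Then
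\begin{align*}
2n\langle f,f'\rangle_\mu=na^2\operatorname{Re}(\chi_+\widetilde\chi_++\chi_-\widetilde\chi_-)\leq\frac{na^2}2\big(|\chi_+|^2+|\widetilde\chi_+|^2+|\chi_-|^2+|\widetilde\chi_-|^2\big).
\end{align*}
By \eqref{eq.H}, $H\geq\rho^{-\tau/2}(\log n)^{-2p}$, so $na^2=o(H)$. Convexity and \eqref{eq.chi} with $u_n=2na^2$ give \eqref{eq.second}.

\emph{Case $i=0$.} Use the function from the first case with $\vartheta=0$. Then $\chi_{\bom}=1$ and $D\geq\rho^{-\tau}$, so $\E\,e^{2n\langle f,f'\rangle_\mu}\leq e^{n^2a^4/(2D)}\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.lower}]
\emph{(i)} Apply Lemma~\ref{lem.prior} with $\rho=\urho_n(\eta)\leq n^{-1/4}$. The likelihood ratios $L_f=d\P_f/d\P_0$ satisfy
\begin{align*}
\E_0[L_fL_{f'}]=\Big(\int e^{ff'}d\mu\Big)^n\leq\exp\big(n\langle f,f'\rangle_\mu+n\|ff'\|_\infty^2\big),
\end{align*}
and $n\|ff'\|_\infty^2\leq(\log n)^{-4}$. By \eqref{eq.second} and Jensen's inequality, $\E_0[(\int L_f\,d\nu_n)^2]\to1$. This implies convergence in total variation. Under the mixture, and hence under $\P_0$, the set $\widehat C_n$ contains a function of norm at least $\ell_n$ with probability at least $1-\gamma-o(1)$. Under $\P_0$ it also contains zero with probability at least $1-\gamma-o(1)$.

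\emph{(ii) and (iii)} We use the following standard fact three times. Suppose that two priors on the model give laws of the sample whose total variation distance tends to zero. Suppose also that, with prior probabilities tending to one, a functional lies in two sets at distance $2\Delta_n$. Then every estimator has error at least $\Delta_n$ with worst-case probability at least $1/2-o(1)$. All responses below take values in $\{-1,1\}$, so the noise condition holds by Hoeffding's lemma.

\emph{The exponent $4/(4+\tau)$.} Let $\mu$ be uniform and
\begin{align*}
\P_f(Y=y,Z=z\,|\,\bX)=\tfrac14\big(1+(y+z)f(\bX)\big).
\end{align*}
Both regression functions equal $f$, and $\psi=-\|f\|_\mu^2$ and $\theta=-\|f\|_\mu^2/(1-\|f\|_\mu^2)$. Compare $f=0$ with $f\sim\nu_n$, where $\nu_n$ comes from Lemma~\ref{lem.prior} with $\rho=\rho_n(\eta)$. Now
\begin{align*}
\E_0[L_fL_{f'}]=(1+2\langle f,f'\rangle_\mu)^n\leq e^{2n\langle f,f'\rangle_\mu},
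\end{align*}
so the total variation distance tends to zero. Both functionals are separated by at least $a^2/4=n^{-4/(4+\tau)}(\log n)^{-2p-4}/4$. This also proves (iii).

\emph{The exponent $1/2$.} Let $Z=Y$ and compare the constant regression functions $c_0$ and $c_0+n^{-1/2}/\log n$, for a small $c_0>0$.

\emph{The exponent $2/p$.} We use moment matching, as in \cite{LNS}. Fix an integer $L\geq1$, and put $m:=\lceil n^{1+2/L}\rceil$ and $\rho:=m^{-1/p}/\log n$. Write $p=t_j/(\alpha\beta_j)$ for a suitable $j$, where now $\alpha=\prod_{\ell>j}(\beta_\ell\wedge1)$. Take $2m$ points of a grid in $[-1,1]^{t_j}$ with spacing of order $m^{-1/t_j}$. A sum of disjoint bumps at these points, with heights $O(\rho^{1/\alpha})$, has $\beta_j$-H\"older norm $O((\rho m^{1/p})^{1/\alpha})=o(1)$. Place it at a node in layer $j$ that receives copies of $t_j$ inputs, and amplify up to the output. This gives points $\bx_1^\pm,\dots,\bx_m^\pm\in[-1,1]^d$ at which $\mF(\eta,K)$ interpolates arbitrary values in $[0,2\rho]$.

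For $w_1,\dots,w_m\in[-1/2,1/2]$, let $Z=Y$ and
\begin{align*}
\P(\bX=\bx_b^\pm,\,Y=y)=\frac{1\pm w_b+y\rho}{4m},\qquad y\in\{-1,1\}.
\end{align*}
The regression function takes the values $\rho/(1\pm w_b)\in[0,2\rho]$. So this law belongs to $\mP(\eta,\eta,K)$, and
\begin{align*}
\psi=1-\frac{\rho^2}m\sum_{b=1}^m\frac1{1-w_b^2}.
\end{align*}
The functions $1,w,\dots,w^L,(1-w^2)^{-1}$ are linearly independent on $[-1/2,1/2]$. Some finitely supported signed measure therefore annihilates all of them but the last. Its normalized positive and negative parts are two laws with the same first $L$ moments and different means of $(1-w^2)^{-1}$. Draw the $w_b$ independently from one or the other. By the law of large numbers, the values of $\psi$ are separated by a constant multiple of $\rho^2$ with probability tending to one.

Under both priors, the labels $b$ of the $n$ observations are independent, uniform, and independent of the $w_b$. Given the labels, the likelihood is a product over $b$ of polynomials in $w_b$, with degree at most the number of observations carrying label $b$. The two mixtures thus agree unless some label occurs more than $L$ times, which has probability at most $n^{L+1}m^{-L}\leq1/n$. Since $L$ can be arbitrarily large, (ii) follows.
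\end{proof}

\subsection{Proofs for Section~\ref{sec.disc}}

\begin{proof}[Proof of Corollary~\ref{cor.dgp}]
Suppose that the posterior $\Pi_n$ gives mass at least $3/4$ to $U:=\{u:\|u-f\|_\mu\leq r\}$, and let $\widehat f$ be its pointwise median. For each $\bx$, the functions $u\in U$ with $|u(\bx)-f(\bx)|\geq|\widehat f(\bx)-f(\bx)|$ have posterior mass at least $1/4$. Therefore
\begin{align*}
|\widehat f(\bx)-f(\bx)|^2\leq4\int_U|u(\bx)-f(\bx)|^2\,\Pi_n(du),
\end{align*}
and integration gives $\|\widehat f-f\|_\mu\leq2r$. Part (i) follows from Theorem~\ref{thm.ball} and the contraction result quoted in Section~\ref{sec.disc}.

For (ii), choose $\beta'\in(\beta_-,\beta_+)$ with $2/\beta'<\tau\wedge4$. The zero function belongs to the class with $q=0$, $t_0=1$ and smoothness $\beta'$. With $\P_0$-probability tending to one, the inflated credible ball therefore contains only functions of norm at most $n^{-1/(2+1/\beta')+o(1)}$, which is eventually smaller than $\ell_n$. By Theorem~\ref{thm.lower}(i), the same holds under $\int\P_f\,d\nu_n(f)$, where the true function has norm at least $\ell_n$. The $\nu_n$-average of the coverage thus tends to zero.
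\end{proof}

\end{document}
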